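\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\cm}{\operatorname{cm}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\begin{document}
\pagestyle{plain}

\title{Failure of K-stable reduction for constant scalar curvature polarizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\geq 2$, we construct a family of polarized manifolds with constant scalar curvature K\"ahler metrics which has no K-semistable $\bQ$-Gorenstein limit, even after base change. The proof rests on the CM minimization conjecture, which we establish for families with smooth general fiber.
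\end{abstract}
\maketitle

\section{Introduction}

The link between stability and constant scalar curvature K\"ahler (cscK) metrics has two purposes. The first is to decide which polarized manifolds carry such a metric. Stoppa \cite{S} and Mabuchi \cite{M} showed that K-stability is necessary. After \cite{CC}, \cite{BJ} and \cite{DZ1}, Trusiani \cite{Tr} proved that uniform K-stability is sufficient, while Liu \cite{Liu} gave a counterexample to the original converse. The second purpose is to compactify the moduli space of these manifolds, and it leads to the following question.

\medskip\noindent
{\bf Problem {\rm (K-stable reduction; cf.~\cite{O3}, \cite{WX})}.}
{\em Does every family of polarized cscK manifolds over a punctured curve acquire a K-semistable limit after a finite base change?}

\medskip
The answer is affirmative for canonically polarized manifolds (see \cite{WX}), for Calabi--Yau manifolds \cite{KNX}, and for anticanonically polarized Fano manifolds \cite{LXZ}. Wang and Xu \cite{WX} showed that the analogous statement fails for asymptotic Chow stability. We show that for general polarizations it fails for K-stability itself. The terms below are defined in Section 2.

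\medskip\noindent
{\bf Main Theorem.}
{\em For every $n\geq2$, there are a smooth projective curve $B$, a Zariski open subset $B^\circ\neq\emptyset$, a point $0\in B\setminus B^\circ$, and a smooth family $(M_b,L_b)$, $b\in B^\circ$, of $n$-dimensional polarized manifolds with the following properties.

{\rm (i)} Each $c_1(L_b)$ contains a cscK metric, and each $\operatorname{Aut}(M_b,L_b)$ is finite.

{\rm (ii)} After any finite base change, every $\bQ$-Gorenstein limit at a point over $0$ is K-unstable.

{\rm (iii)} Every normal model over a finite base change, whatever its singularities, fails to be CM-minimal at each point over $0$ after a further base change. For $n\geq3$ this holds even for real polarizations.}

\medskip
Thus K-semistable $\bQ$-Gorenstein varieties do not satisfy the existence part of the valuative criterion of properness. In dimension two the obstruction is an irrational number, as in Liu's example, for which Tian and Zhang \cite{TZ} propose allowing real polarizations. In our higher-dimensional examples the optimal degeneration is governed by a N\'eron--Tate metric, which comes from no model, real or rational.

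To pass from (iii) to (ii), we prove the CM minimization conjecture of Odaka and Wang--Xu (see \cite{H}) for families with smooth general fiber.

\medskip\noindent
{\bf Minimization Theorem.}
{\em A model whose fiber over $0$ is a K-semistable $\bQ$-Gorenstein limit is CM-minimal at $0$.}

\medskip
This was known for stable limits \cite{WX}, for Calabi--Yau limits \cite{O3}, for Fano limits \cite{BX}, and for limits which are cscK manifolds or specially K-stable \cite{H}; see also \cite{Fr}. Here the limit may be reducible, and only ordinary K-semistability is assumed.

The difficulty is the following. As in \cite{BX} and \cite{H}, a competing model defines a filtration on the coordinate ring of the limit. It need not be finitely generated, and truncating it preserves its volume approximately but gives no control of its Futaki invariant. We truncate instead the filtration attached to $\cL-sK$, for small $s>0$. This gives a semiample class $\cA$ over a two-dimensional base. We then restore the polarization by taking the log canonical model of
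$$
\cA+s(K+\partial),
\leqno{(1.1)}
$$
where $\partial$ is a reduced boundary. The model contains a test configuration whose Futaki invariant is bounded by a difference quotient of volumes. Perturbing in the canonical direction is an idea of Li--Xu \cite{LX}, and (1.1) is an algebraic relative of the deformations of Darvas--Zhang \cite{DZ1}, \cite{DZ2}. For smooth varieties, the loss under truncation was first overcome in \cite{Tr}. We use no result of \cite{DZ1}, \cite{DZ2} or \cite{Tr}.

Section 2 fixes the terminology, and Section 3 proves the Minimization Theorem. The families are constructed in Section 4, and the Main Theorem is proved in Section 5. Two lemmas on abelian fibrations are left to the Appendix.

\section{K-stability and limits}

We work over $\mathbb C$. Line bundles are written additively, may have rational coefficients, and are often identified with their pullbacks. A scheme is {\it demi-normal} if it is reduced, equidimensional, $S_2$, and nodal in codimension one.

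Let $X$ be a demi-normal projective scheme of dimension $n$ with $K_X$ $\bQ$-Cartier, and let $L$ be ample. Put
$$
\sigma:=-n\,(K_X\cdot L^{n-1})/L^n .
$$
A {\it test configuration} $(\cT,\cN)$ for $(X,L)$ is a flat polarized family over the $z$-line, equivariant for $T=\mathbb C^*$, with fiber $(X,L)$ at $z=1$. If $N_m$ and $w_m$ are the dimension and the total weight of $H^0(\cT_0,m\cN)$, then
$$
\frac{w_m}{mN_m}=F_0+F_1m^{-1}+\cdots .
\leqno{(2.1)}
$$

\noindent
{\em Definition $2.2$} (\cite{D}, with the signs of \cite{M}).
$(X,L)$ is {\it K-semistable} if $F_1\leq0$ for all test configurations, and {\it K-unstable} otherwise.

\medskip
We always extend $\cT$ over $\bP^1$, trivially at $z=\infty$. Let $\cT^\nu$ be its normalization, and let $\mathcal D\subset\cT^\nu$ be the closure of the conductor divisor of the part $z\neq0$. Put
$$
\mathcal F(\cT,\cN):=\bigl(K_{\cT^\nu}+\mathcal D+(\cT^\nu_0)_{\rm red}+\cT^\nu_\infty\bigr)\cdot\cN^n+\frac{\sigma}{n+1}\,\cN^{n+1}.
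\leqno{(2.3)}
$$

\noindent
{\bf Fact 2.4.} {\em If $(X,L)$ is K-semistable, then $X$ is semi-log canonical, and $\mathcal F(\cT,\cN)\geq0$ for every test configuration.}

\medskip
The first assertion is due to Odaka \cite{O1} (with \cite{OX}). For the second, make the base change $z\mapsto z^d$, with $d$ sufficiently divisible, and normalize along the central fiber. By the intersection formula of \cite{W} and \cite{O2} (see also \cite{BHJ}), the resulting test configuration satisfies $-2L^nF_1=d\,\mathcal F(\cT,\cN)$.

Now let $(M,L)\to B^\circ$ be a smooth projective family of connected polarized $n$-folds over an open subset of a smooth projective curve $B$, and let $0\in B\setminus B^\circ$. A {\it model} $(\cM,\cL)$ consists of a normal variety $\cM$, projective over $B$ and extending $M$, and a relatively ample $\bQ$-line bundle $\cL$ extending $L$. In an {\it $\bR$-model}, the relatively ample class $\cL$ is a $\bQ$-line bundle extending $L$ plus a real combination of Cartier divisors lying over $B\setminus B^\circ$. Set
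\begin{align*}
K^{\log}_{\cM}&:=K_{\cM/B}+\textstyle\sum_b\bigl((\cM_b)_{\rm red}-\cM_b\bigr),\\
\cm(\cM,\cL)&:=K^{\log}_{\cM}\cdot\cL^n+\frac{\sigma}{n+1}\,\cL^{n+1},\tag{2.5}
\end{align*}
where $\sigma$ is computed on a general fiber. Up to a positive constant, this is the degree of the CM line bundle when the fibers are reduced, and is at most that degree in general.

The number (2.5) is unchanged by adding fibers to $\cL$, or by pulling $\cL$ back to a normal modification. Normalized base change multiplies it by the degree. Models can be glued along $M$, and the difference of (2.5) for two models is a sum of local contributions from the points of $B\setminus B^\circ$.

\medskip\noindent
{\em Definition $2.6$.}
(i) A model or $\bR$-model is {\it CM-minimal at $0$} if $\cm$ cannot be lowered by replacing it near $0$ by another model.

(ii) The fiber $(\cM_0,\cL_0)$ of a model is a {\it $\bQ$-Gorenstein limit} if $\cM_0$ is demi-normal and $K_{\cM}$ is $\bQ$-Cartier near $\cM_0$.

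\medskip
Base change preserves condition (ii) and does not change the limit. We shall also need Zariski's lemma in the following form (\cite{LX}, Lemma 1; \cite{YZ}).

\medskip\noindent
{\bf Fact 2.7.} {\em Let $\mathcal V$ be normal, projective and flat over the local ring of a divisor on a smooth variety, with geometrically connected fibers of dimension $r\geq1$. Let $\delta$ be an $\bR$-Cartier divisor supported on the special fiber, and let $h$ be a relatively ample real class. Then $\delta^2\cdot h^{r-1}\leq0$, with equality only if $\delta$ is a multiple of the special fiber.}

\section{The CM degree and the Futaki invariant}

This section proves the Minimization Theorem. Let $(\cM,\cL)$ satisfy its hypothesis. By Fact 2.4 and inversion of adjunction \cite{Kw}, the pair $(\cM,\cM_0)$ is log canonical near $\cM_0$. Let $(\cM',\cL')$ be a model which agrees with $(\cM,\cL)$ away from $0$.

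The difference of the degrees is local, so we may assume that both models are smooth away from the fibers over $0$. After blowing up $\cM'$ and slightly perturbing $\cL'$, we may also assume that $\cM'$ is smooth and dominates $\cM$, and that $\cM'_0$ has simple normal crossing support. With $K:=K^{\log}_{\cM}$ and $K':=K^{\log}_{\cM'}$, write
$$
\cL'=\cL+D,\qquad K'=K+\textstyle\sum_E a_EE,
$$
where $E$ runs through the components of $\cM'_0$. Here $a_E$ is the log discrepancy of $E$ for $(\cM,\cM_0)$. Adding fibers to $\cL'$, we assume that $D\geq\cM'_0$.

For small rational $s\geq0$, the classes $\cL(s):=\cL-sK$ and $\cL'(s):=\cL'-sK'$ are relatively ample. Their difference $D(s):=D-s\sum a_EE$ is at least $\frac12\cM'_0$. The polynomial $e(s):=\cL'(s)^{n+1}-\cL(s)^{n+1}$ satisfies
$$
\cm(\cM',\cL')-\cm(\cM,\cL)=\frac{-\dot e(0)+\sigma\, e(0)}{n+1}.
\leqno{(3.1)}
$$
By Fact 2.4, it suffices to prove the following.

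\medskip\noindent
{\bf Lemma 3.2.} {\em For every small rational $s>0$, there is a test configuration $(\cT,\cN)$ for $(\cM_0,\cL_0)$ such that}
$$
\mathcal F(\cT,\cN)\;\leq\;\cm(\cM',\cL')-\cm(\cM,\cL)+O(s).
$$

\noindent
{\em Proof$:$} All constants below are independent of $s$. The integers $k$ and $m$ are large and sufficiently divisible, and $t$ is a local parameter at $0$. Let $Z_1,\dots,Z_r$ be the components of $\cM_0$.

\smallskip\noindent
{\it Step 1: Truncation.} Let $V_k(s)\subset V'_k(s)$ be the stalks at $0$ of the direct images of $k\cL(s)$ and $k\cL'(s)$. Choose a basis $\{x_j\}$ of $V_k(s)$ such that $\{t^{-\lambda_j}x_j\}$ is a basis of $V'_k(s)$. Then $\lambda_j\geq k/2$. On $\cM_0\times\bP^1$, consider the graded linear series
$$
W_k(s):=\operatorname{span}\{\,z^{-\lambda}x_{|\cM_0}\;;\;\lambda\geq0,\ x\in V_k(s)\cap t^\lambda V_k'(s)\,\}.
$$
The sections $z^{-\lambda}x_{j|\cM_0}$ with $0\leq\lambda\leq\lambda_j$ form a basis. Since $\sum\lambda_j$ is the length of $V'_k(s)/V_k(s)$, the Riemann--Roch theorem gives
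$$
\dim W_k(s)=e(s)\,\frac{k^{n+1}}{(n+1)!}+o(k^{n+1}).
\leqno{(3.3)}
$$
The restriction of $W_k(s)$ to each $Z_i\times\bP^1$ defines a birational map, and the dimensions of these restrictions add up to at least $\dim W_k(s)$. By Fujita approximation for such series (\cite{LM}, Theorem 3.5), the volume of each restricted series is approximated by the normalized moving self-intersection number of a single high degree piece. So we can fix $m$ such that these numbers $\alpha_i$, for $W_m(s)$, satisfy
$$
\textstyle\sum_i\alpha_i\;\geq\;e(s)-s^2 .
\leqno{(3.4)}
$$

From now on $\{x_j\}$ is the basis for $k=m$. Restrict the models to a small affine neighborhood $U$ of $0$, on which $K_B$ is trivial and $t$ vanishes only at $0$. Let
$$
\Sigma:=\{t=0\}+\{z=0\}+\{z=\infty\}\subset U\times\bP^1 .
$$
Take a $T$-equivariant log resolution $\cW\to\cM\times\bP^1$, isomorphic outside the preimage of $\Sigma$, which principalizes the fractional ideal $(z^{-\lambda_j}x_j)_j$ along $z=0$. The reduced preimage $\partial$ of $\Sigma$ has simple normal crossings. There is an effective $\bQ$-divisor $G$ over $z=0$ such that, for
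$$
\cA:=\cL(s)+G,
$$
the sections $z^{-\lambda}x_j$, $0\leq\lambda\leq\lambda_j$, generate $m\cA$. On the strict transform of $Z_i\times\bP^1$ we have $\cA^{n+1}=\alpha_i$. Since $\lambda_j\geq m/2$, the class $\cA-\frac12\{z=0\}$ is still nef there. Hence $\alpha_i\geq\frac{n+1}{2}\,\cL(s)^n\cdot Z_i$, which is bounded below by a positive constant.

Because $(\cM,\cM_0)$ is log canonical,
$$
K_{\cW}+\partial=K+A,\qquad A\geq0,
$$
and $A$ is exceptional over the part $z\neq0$. For a component $E$ of $\cM'_0$, let $v_E$ be the monomial extension of $\ord_E$ with $v_E(z)=\ord_E(t)$. We may assume that each $v_E$ is a divisor on $\cW$. It is a log canonical place of $\cM'\times\bP^1$ with the reduced preimage of $\Sigma$, so $v_E(A)=a_E$. Moreover $v_E(z^{-\lambda}x)=\ord_E(t^{-\lambda}x)$, and the sections $t^{-\lambda_j}x_j$ generate $m\cL'(s)$, so $v_E(G)=\ord_ED(s)$. Thus
$$
v_E(G+sA)=\ord_E D.
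\leqno{(3.5)}
$$

\noindent
{\it Step 2: The test configuration.} Consider
$$
\cA+s(K_{\cW}+\partial)\;=\;\cL+G+sA .
\leqno{(3.6)}
$$
Let $H\sim_{\bQ}s^{-1}\cA$ be a small multiple of a general member of a high multiple of $|m\cA|$. Then $(\cW,\partial+H)$ is log canonical, and it becomes klt when we subtract a small multiple of the pullback of $\Sigma$. Its log canonical class is $s^{-1}$ times (3.6), which is big over $U\times\bP^1$. By \cite{BCHM}, Theorem 1.2, the log canonical model $\cZ$ over $U\times\bP^1$ exists.

The variety $\cZ$ is the relative Proj of the section ring of (3.6). So it is independent of $H$ and carries a $T$-action. Let $\cN$ be the induced relatively ample class. Over $z\neq0$ we have $G=0$ and $A$ is exceptional, so there $(\cZ,\cN)$ is the product of $(\cM,\cL)$ with $\bP^1\setminus\{0\}$. The closure $\cT\subset\cZ$ of $\cM_0\times(\bP^1\setminus\{0\})$ is therefore a test configuration for $(\cM_0,\cL_0)$. Let $\cT_i$ be its components, and put $\ell_i:=\cN^{n+1}\cdot\cT_i$.

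Fix $C$ such that $K+C\cL(s)$ is relatively ample for all small $s$. The class
$$
\mathcal P:=(1-Cs)\cA+s\,(K+C\cL(s))
$$
is semiample, and (3.6) exceeds it by the effective divisor $CsG+sA$. Hence $\cN-\mathcal P$ is effective on a common resolution of $\cW$ and $\cZ$. It is supported over $z=0$, since both classes equal $\cL$ elsewhere. It follows that $\cN$ is nef on $\cT$, and that
$$
\ell_i\;\geq\;\mathcal P^{n+1}\cdot\cT_i\;\geq\;(1-Cs)^{n+1}\alpha_i .
\leqno{(3.7)}
$$

\noindent
{\it Step 3: An upper bound for the volume.} The space $H^0(\cT,k\cN)$ is spanned by eigensections $z^{-\lambda}\bar x$ with $\lambda\geq0$. By Serre vanishing on $\cZ$ over the affine base $U\times\mathbb A^1$, each of them lifts to an eigensection $z^{-\lambda}x$ of $k\cN$ on that part of $\cZ$, where $x\in V_k(0)$. This is a section of $k$ times (3.6). By (3.5),
$$
\ord_E(t^{-\lambda}x)=v_E(z^{-\lambda}x)\geq-k\ord_ED\qquad\text{for every }E,
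$$
which means that $x\in t^\lambda V'_k(0)$. Thus $H^0(\cT,k\cN)\subset W_k(0)$, and (3.3) gives
$$
\textstyle\sum_i\ell_i\;\leq\;e(0).
\leqno{(3.8)}
$$
From (3.4), (3.7) and (3.8), we obtain
$$
\ell_i-\alpha_i=O(s),\qquad \cN^{n+1}\cdot\cT=e(0)+O(s).
\leqno{(3.9)}
$$

\noindent
{\it Step 4: Adjunction.} Let $\Delta$ be the image of $\partial+H$ on $\cZ$. The pair $(\cZ,\Delta)$ is log canonical, and each $\cT_i$ has coefficient one in $\Delta$. On the normalization $\cT_i^\nu$, adjunction gives
$$
s^{-1}\cN\sim_{\bQ}K_{\cT_i^\nu}+\operatorname{Diff}_i .
$$
Over $z\neq0$, the different is the sum of the conductor, the fiber at infinity, and the restriction of $H$.

Now take a component of the fiber of $\cT_i^\nu$ over $z=0$. Its image has codimension two in $\cZ$. It lies on $\cT_i$ and on some component of the Cartier divisor $\{z=0\}$, and these are two distinct divisors of coefficient one in $\Delta$. By the classification of log canonical surface pairs (\cite{Ko}, Section 3.3), our component has coefficient one in $\operatorname{Diff}_i$.

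Choose a resolution of $\cT_i^\nu$ which maps to $\cW$. As $H$ is general, its pullback has no component over $z=0$. Writing $\kappa_i$ for the contribution of $\cT_i^\nu$ to the first term of (2.3), we get
$$
s\,\kappa_i\;\leq\;\ell_i-\cA\cdot\cN^n\cdot\cT_i\;\leq\;\ell_i-\alpha_i^{1/(n+1)}\ell_i^{\,n/(n+1)}.
$$
The intersection is computed on that resolution, and the second inequality is the Khovanskii--Teissier inequality for nef classes (\cite{La}, Theorem 1.6.1).

The $\alpha_i$ are bounded above, and bounded away from zero. By (3.9), the right-hand side is therefore $(\ell_i-\alpha_i)/(n+1)+O(s^2)$. Summing over $i$ and using (3.4), (3.8) and (3.9), we find
$$
\mathcal F(\cT,\cN)\;\leq\;\frac{e(0)-e(s)}{(n+1)s}+\frac{\sigma\,e(0)}{n+1}+O(s).
$$
In view of (3.1), this proves the lemma.
\qed

\section{Families of constant scalar curvature}

We begin with a known existence criterion (cf.~\cite{C}, \cite{SW}).

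\medskip\noindent
{\bf Lemma 4.1.} {\em Let $(X,L)$ be a polarized manifold. Suppose that $\operatorname{tr}_\omega\chi$ is constant for a smooth form $\chi\geq0$ in $c_1(K_X)$ and a K\"ahler form $\omega$ in $c_1(L)$. Then $c_1(L)$ contains a cscK metric, and $\operatorname{Aut}(X,L)$ is finite.}

\medskip\noindent
{\em Proof$:$} Up to a bounded term, the K-energy is the sum of the entropy and the functional $J_\chi$ of \cite{C}. Since $\chi\geq0$, the latter is convex along weak geodesics. It has $\omega$ as a critical point, so it is bounded below. The entropy is coercive by the positivity of Tian's $\alpha$-invariant, so \cite{CC} gives a cscK metric. As $K_X$ is nef, $X$ is not uniruled, and hence the linear algebraic group $\operatorname{Aut}(X,L)$ is finite.
\qed

\medskip\noindent
{\it The family for $n=2$.} Let $P=\bP^1\times\bP^1$ and $B=\bP^1$, and denote classes on $P$ by their bidegrees. Blow up $P\times B$ along a smooth curve of bidegree $(1,1)$ in $P\times\{0\}$, and let $E$ be the exceptional divisor. On the blow-up, $(a,b)-yE$ is relatively ample for $0<y<\min(a,b)$, and
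$$
((a,b)-yE)^2\cdot E=2y(a+b)-2y^2 .
\leqno{(4.2)}
$$
Let $\cX$ be the double cover branched along a general member of the free linear system $|2((4,4)-2E+N\Phi)|$, where $\Phi$ is a fiber and $N\gg0$. Then $\cX$ is smooth, $\cX_0$ is reduced with simple normal crossings, and
$$
K_{\cX/B}=\Psi:=(2,2)-E+N\Phi .
$$
Let $M\to B^\circ$ consist of the smooth fibers, polarized by $L=(4,3)$. Then
$$
c:=-\sigma=7/6,\qquad cL-K_{M_b}=(8/3,\,3/2).
$$
The last class is ample and has the same square as $K_{M_b}$. Fix a K\"ahler form $\chi\in c_1(K_{M_b})$. By Yau's theorem there is a K\"ahler form $\omega'\in c_1(cL-K_{M_b})$ with $\omega'^2=\chi^2$. Then $\omega=(\omega'+\chi)/c$ satisfies $\operatorname{tr}_\omega\chi=c$, so Lemma 4.1 applies.

\medskip\noindent
{\it The family for $n\geq3$.} Put $g=n-1\geq2$. Let $Q$ be a connected fine moduli space of principally polarized abelian $g$-folds with level $3$ structure, and put $d=\dim Q$. Its Satake compactification $\bar Q$ is projective, with boundary of codimension $g\geq2$.

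Fix a boundary point $p$. By Bertini's theorem, $d-1$ general hypersurfaces of large degree through $p$ cut out an irreducible curve which meets the boundary only at $p$. Its geometric genus is at least two, by adjunction on a resolution of the blow-up of $p$. Move each hypersurface in a general pencil with parameter $t\in B=\bP^1$. The general member of the resulting family is a smooth complete curve in $Q$.

Resolve the total space, blowing up a point over $(p,0)$ if necessary. We obtain a smooth projective surface $S\to B$. The universal family gives an abelian scheme $f:M\to S^\circ$, where $S^\circ$ is the preimage of a suitable $B^\circ$. The fiber $S_0$ has two components with the following properties:

\smallskip\noindent
(4.3) a curve $\Gamma_0$ of geometric genus at least two, over whose generic point $M$ has good reduction;

\smallskip\noindent
(4.4) a curve $\Gamma_1$, over whose generic point $M$ does not have potentially good reduction.

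\smallskip\noindent
For $\Gamma_1$ we take any component mapping to $p$. Indeed, potentially good reduction would extend the classifying map to $Q$ itself. Both properties persist after a finite base change, at every point over $0$.

Let $\Theta$ be a symmetric, rigidified, $f$-ample line bundle, so that $[2]^*\Theta=4\Theta$. Put
$$
L:=\Theta+K_{M/B^\circ}.
$$
On $M_b$, the class $c_1(\Theta)$ is represented by the Betti form $\beta$. This form is semipositive of rank $g$, and positive along the fibers of $f$ (see \cite{Mok}). In particular, $\Theta$ is nef on $M_b$ and $\Theta^n\cdot M_b=0$.

The canonical bundle of $M_b$ is the pullback of the sum of $K_{S_b}$ and the Hodge line bundle. It is thus represented by the pullback $\chi$ of a K\"ahler form on $S_b$. The form $\omega=\beta+\chi$ is K\"ahler, and $\operatorname{tr}_\omega\chi=1$. Hence Lemma 4.1 applies, and $\sigma=-1$.

\section{Proof of Main Theorem}

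Part (i) was shown in Section 4. Part (ii) follows from (iii) and the Minimization Theorem, since base change does not affect a $\bQ$-Gorenstein limit. We now prove (iii). After a base change, we keep the notation $B$ and $0$, and pull back the objects of Section 4.

\medskip\noindent
{\bf Case 1: $n=2$.} The pullback of $\cX$ is normal near $0$, with reduced fiber, and $(\cX,\cX_0)$ is log canonical. Put $\cL_x:=(4,3)-xE$ for $0<x<3$, and set
$$
y_*:=\frac{25-\sqrt{193}}{12}\in\Bigl(\frac{11}{12},\,1\Bigr),\qquad x_*:=\frac{y_*+1}{c},\qquad \cL_*:=\cL_{x_*}.
$$
Modulo fibers, $c\cL_*-\Psi=(8/3,3/2)-y_*E$. Since $6y_*^2-25y_*+18=0$, formula (4.2) shows that $(c\cL_*-\Psi)^2-\Psi^2$ has degree zero on $E$. It has degree zero on a whole fiber, hence on the other component as well. By the projection formula,
$$
(2\Psi\cdot\cL_*-c\,\cL_*^2)\cdot\delta=0
\leqno{(5.1)}
$$
for every divisor $\delta$ lying over $0$ on a modification of $\cX$. Furthermore, modulo fibers,
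$$
2c\cL_*-3\Psi=(10/3,\,1)-(2y_*-1)E,
$$
and this class is relatively ample.

Let $(\cM,\cL)$ be any model. We work near $0$, on the normalized graph of $\cM\dashrightarrow\cX$. There $K^{\log}=\Psi+A$ with $A\geq0$, and $\delta:=\cL-\cL_*$ is supported over $0$. Expanding (2.5) and using (5.1), we find that the local difference of degrees is
$$
\cm(\cM,\cL)-\cm(\cX,\cL_*)=A\cdot\cL^2-\tfrac13\,\delta^2\cdot(c\cL+2c\cL_*-3\Psi).
$$
The class in parentheses is relatively ample on the graph. The divisor $\delta$ is not a multiple of the fiber, because $\cL$ is rational and $x_*$ is not. By Fact 2.7 the difference is strictly positive. So $(\cX,\cL_x)$ has smaller local degree than $(\cM,\cL)$ for rational $x$ near $x_*$.

\medskip\noindent
{\bf Case 2: $n\geq3$.} After a further base change, $M$ has a semistable extension over $B$. Suppose, for a contradiction, that an $\bR$-model $(\cM,\cL)$ is CM-minimal at $0$.

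\smallskip\noindent
{\it Step 1: A formula for the degree.} The class $K_M$ is semiample over $B^\circ$. By \cite{HX}, Theorem 1.1, the semistable extension therefore has a good minimal model $\cX^{\min}$ over $B$, unchanged over $B^\circ$. Its fibers are reduced, and the pairs $(\cX^{\min},\cX^{\min}_b)$ are dlt. Let $f:\cX^{\min}\to\cC$ be the morphism to the relative canonical model. Here $\cC$ is a normal projective surface extending $S^\circ$, and
$$
K_{\cX^{\min}/B}=f^*\Psi
$$
for a class $\Psi$ on $\cC$ which is ample over $B$. On any normal extension of $M$ mapping to $\cC$, we have
$$
K^{\log}=\Psi+\textstyle\sum_Ea(E)\,E,\qquad a(E)\geq0 .
$$
The sum is over the vertical prime divisors, and $a(E)$ is the log discrepancy with respect to $\cX^{\min}$ and its fiber.

By an {\it extension of $\Theta$} we mean a normal variety $\cX$, projective over $\cC$ and extending $M$, with a real class $\vartheta$ which extends $\Theta$ in the sense of Section 2 and is ample over $\cC$. Every $\bR$-model gives one: take the normalized graph of its map to $\cC$, with $\vartheta=\cL-\Psi$. Since $\sigma=-1$ and $\Psi^3=0$, formula (2.5) becomes
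$$
\cm=\sum_Ea(E)\,\cL^n\cdot E-\frac{\vartheta^{n+1}}{n+1}+c_0 .
\leqno{(5.2)}
$$
Here $c_0=\frac n2\Psi^2\cdot\vartheta^{n-1}$ is independent of the model, as $\Psi^2$ is a zero-cycle on $\cC$. By Lemma 6.1, every extension of $\Theta$ satisfies
$$
\vartheta^{n+1}\leq0 .
\leqno{(5.3)}
$$

\noindent
{\it Step 2: A minimizing sequence.} On the $\bQ$-factorial variety $\cX^{\min}$, the closure of $\Theta$ is big over $\cC$ and the canonical class is trivial over $\cC$. By \cite{BCHM}, this closure has an ample model $(\cX^0,\vartheta_0)$ over $\cC$, on which $K^{\log}=\Psi$.

Let $\nu_j:\cX^j\to\cX^0$ be the normalization in the covering $[2^j]:M\to M$, and put $\vartheta_j:=4^{-j}\nu_j^*\vartheta_0$. This is an extension of $\Theta$. Since $\nu_j$ is \'etale over $B^\circ$ and has degree $4^{j(n-1)}$,
$$
K^{\log}_{\cX^j}=\Psi,\qquad \vartheta_j^{n+1}=16^{-j}\,\vartheta_0^{n+1}.
$$
For large $j$, the class $\vartheta_j+\Psi=4^{-j}\nu_j^*(\vartheta_0+4^j\Psi)$ is ample over $B$. So we obtain models whose degrees tend to $c_0$.

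Let $(\cX,\vartheta)$ be the extension of $\Theta$ given by $(\cM,\cL)$. Let $\tilde\vartheta_j$ be obtained by gluing $\vartheta$ near $0$ to $\vartheta_j$ away from $0$. By CM-minimality and (5.2),
$$
\sum_{E\subset\cX_0}a(E)\,\cL^n\cdot E-\frac{\tilde\vartheta_j^{\,n+1}}{n+1}\;\leq\;-\frac{\vartheta_j^{n+1}}{n+1}\;\longrightarrow\;0 .
$$
Both terms on the left are nonnegative. Hence
$$
a(E)\,\cL^n\cdot E=0\ \text{ for all }E\subset\cX_0,\qquad\text{and}\qquad \tilde\vartheta_j^{\,n+1}\to0 .
\leqno{(5.4)}
$$

It follows that {\em $\vartheta$ is nef on $\cX_0$}. Indeed, suppose that $\vartheta\cdot\Gamma<0$ for a curve $\Gamma\subset\cX_0$. Let $F$ be the exceptional Cartier divisor of the normalized blow-up of $\Gamma$, and let $\mu>0$ be the multiplicity of $\cX$ along $\Gamma$. For small $\varepsilon>0$, the class $\tilde\vartheta_j-\varepsilon F$ is an extension of $\Theta$, and
$$
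(\tilde\vartheta_j-\varepsilon F)^{n+1}-\tilde\vartheta_j^{\,n+1}=-(n+1)\,\mu\,(\vartheta\cdot\Gamma)\,\varepsilon^n+O(\varepsilon^{n+1}).
$$
The right-hand side is positive and independent of $j$. This contradicts (5.3) and (5.4).

\smallskip\noindent
{\it Step 3: The model over $\Gamma_0$.} Let $\mathcal G$ be the abelian scheme extending $M$ over the generic point of $\Gamma_0$, and let $Y$ be the divisor given by its special fiber. By (4.3) and subadditivity of the Kodaira dimension over curves \cite{Ka}, we have $\kappa(Y)\geq1$.

Divisors exceptional over a smooth variety are uniruled, and so are those contracted by the minimal model program. Hence $Y$ is a component of $\cX_0^{\min}$, and $a(Y)=0$. If $f(Y)$ were a point, adjunction would give $K_{Y^\nu}+\operatorname{Diff}\sim_{\bQ}0$, and so $\kappa(Y)\leq0$. Thus $\Gamma_0$ is a curve on $\cC$, and $\Psi\cdot\Gamma_0>0$.

On $\mathcal G$ we have $K^{\log}=\Psi$, and the pair $(\mathcal G,Y)$ is plt. Therefore $a(E)>0$ for every divisor $E\neq Y$ dominating $\Gamma_0$. On the other hand, if a component $E$ of $\cX_0$ dominates $\Gamma_0$, then nefness gives
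$$
\cL^n\cdot E\;\geq\; n\,\vartheta^{n-1}\cdot\Psi\cdot E\;>\;0 .
$$
By (5.4), $Y$ is the only such component. Over the generic point of $\Gamma_0$, the varieties $\cX$ and $\mathcal G$ are thus isomorphic in codimension one, and $\Theta$ is ample on both. Hence they coincide there.

\smallskip\noindent
{\it Step 4: The model over $\Gamma_1$.} Let $\nu:\cX'\to\cX$ be the normalization in $[2]$, and put $\vartheta':=\frac14\nu^*\vartheta$. This extension of $\Theta$ is also nef on the fiber over $0$. Choose a smooth surface $S'$ dominating both $S$ and $\cC$, and let $\cZ$ be the normalized closure of $M$ in $\cX\times\cX'\times S'$, with projection $f:\cZ\to S'$. The class $h:=\vartheta+\vartheta'$ is ample over $S'$. Near $0$, the difference $\delta:=\vartheta'-\vartheta$ is a divisor supported on $\cZ_0$.

For each $i$, the numbers $\vartheta^i\cdot\vartheta'^{\,n-i}\cdot E$, where $E$ runs through the components of $\cZ_0$, are nonnegative. Their sum with multiplicities is $\Theta^n\cdot M_b=0$, so they all vanish. Consequently the divisor
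$$
\gamma:=f_*(\delta^2\cdot h^{n-2}),
$$
which is supported on $S'_0$, has degree zero on every component of $S'_0$. By Zariski's lemma, $\gamma$ is a multiple of $S'_0$.

Over the generic point of $\Gamma_0$, both $\cX$ and $\cX'$ equal $\mathcal G$ by Step 3. There $\delta$ is a multiple of the fiber, so $\Gamma_0$ has coefficient zero in $\gamma$. Hence $\gamma=0$. Fact 2.7 now shows that $\delta$ is a multiple of the fiber over the local ring $R$ of $\Gamma_1$ in $S'$.

Let $\mathcal V$ and $\mathcal V'$ be the normal projective models over $R$ obtained from $\cX$ and $\cX'$ by base change. The ample classes $\vartheta$ on $\mathcal V$ and $\vartheta'$ on $\mathcal V'$ agree numerically on the graph of $\mathcal V\dashrightarrow\mathcal V'$. So neither projection of the graph contracts a curve, and $\mathcal V=\mathcal V'$. Thus $[2]$ extends to a finite endomorphism of $\mathcal V$. By Lemma 6.2, $M$ has potentially good reduction along $\Gamma_1$. This contradicts (4.4) and completes the proof.
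\qed

\medskip\noindent
{\em Remark $5.5$.} The hypotheses on limits in (ii) are those of Odaka's theorem \cite{O1}. For any other reduced limit, (iii) still gives a destabilizing {\em filtration} in the sense of \cite{BX} and \cite{H}, namely the one induced by a model of smaller degree. We do not claim a destabilizing test configuration in that case.

\section{Appendix}

We prove the two lemmas used in Case 2, keeping its notation.

\medskip\noindent
{\bf Lemma 6.1.} {\em Every extension $(\cX,\vartheta)$ of $\Theta$ satisfies $\vartheta^{n+1}\leq0$.}

\medskip\noindent
{\em Proof$:$} By continuity we may assume that $\vartheta$ is rational. Let $m$ be large and divisible, and put $\mathcal E_m:=f_*\mathcal O(m\vartheta)$. The higher direct images vanish and $\cC$ is a surface, so
$$
\chi(\cX,m\vartheta)\leq h^0(\cX,m\vartheta)+h^2(\cX,m\vartheta).
$$
Fix $b\in B^\circ$. We claim that, for a constant $C$ and all $a\geq Cm$,
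$$
H^0(\cX,m\vartheta-aM_b)=0,\qquad H^2(\cX,m\vartheta+aM_b)=0 .
$$
The first vanishing follows by intersecting with the $n$-th power of an ample class. For the second, choose a very ample $H$ on $\cC$ such that $\vartheta+f^*H$ is ample. By Serre vanishing and Castelnuovo--Mumford regularity, $\mathcal E_m(mH)$ is globally generated. Hence $H^2(\cC,\mathcal E_m(a\cC_b))$ is a quotient of a sum of copies of $H^2(\cC,a\cC_b-mH)$. This last group is dual to $H^0(\cC,K_{\cC}+mH-a\cC_b)$, which vanishes for $a\geq Cm$.

Using the restriction sequence for $M_b$ repeatedly, we get
$$
h^0(\cX,m\vartheta)+h^2(\cX,m\vartheta)\leq (Cm+1)\bigl(h^0(M_b,m\Theta)+h^1(M_b,m\Theta)\bigr).
$$
On $M_b$, the class $\Theta$ is nef with $\Theta^n=0$, so both dimensions on the right are $O(m^{n-1})$ (\cite{La}, Section 1.4). Thus $\chi(\cX,m\vartheta)\leq O(m^n)$, and $\vartheta^{n+1}\leq0$.
\qed

\medskip\noindent
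{\bf Lemma 6.2.} {\em Let $R$ be the local ring of a divisor on a smooth complex variety, and let $G$ be an abelian variety over its fraction field $F$. If $[2]$ extends to a finite endomorphism of a normal projective model $\mathcal V$ of $G$ over $R$, then $G$ has potentially good reduction.}

\medskip\noindent
{\em Proof$:$} The endomorphism permutes the components of the special fiber. Fix a component $E$, of multiplicity $b$. For $N=2^j$ with $j$ sufficiently divisible, $E$ is the only divisor above $E$ under $[N]$. Since $[N]$ fixes a uniformizer of $R$, it is unramified there.

The Galois closure of the corresponding extension of $F(G)$ is then unramified over $E$, and it contains the field $F(G[N])$. So the ramification index of $F(G[N])$ over $F$ divides $b$. The inertia group therefore acts on the $2$-adic Tate module through a finite quotient. By \cite{ST}, Theorem 2, this is equivalent to potentially good reduction.
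\qed

\end{document}
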